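\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Id}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Sharp uniform estimates in higher dimensions]{Sharp uniform estimates for bilinear Hilbert transforms and maximal functions along polynomial curves in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider two polynomial curves in $\R^n$ with no monomial in common and $D$ monomials altogether. We bound the associated bilinear maximal function in $L^r$ for $r>\frac{D-1}{D}$, and the bilinear Hilbert transform for $\frac{D-1}{D}<r<2$, uniformly in the coefficients and in $n$. In general the lower index cannot be decreased. In particular, the triangular Hilbert transform along the parabola is bounded for all $\frac12<r<2$.
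\end{abstract}

\maketitle

\section{Introduction}

Let $P,Q:\R\to\R^n$ be nonzero polynomials of degree at most $d$ with $P(0)=Q(0)=0$. For Schwartz functions $f,g$ on $\R^n$, set
\begin{align*}
H_{P,Q}(f,g)(x)&=\mathrm{p.v.}\int_\R f(x-P(t))\,g(x-Q(t))\,\frac{dt}{t},\\
M_{P,Q}(f,g)(x)&=\sup_{\eps>0}\frac1{2\eps}\int_{-\eps}^{\eps}|f(x-P(t))\,g(x-Q(t))|\,dt.
\end{align*}
We write $S(P)$ for the set of $j$ such that $t^j$ has a nonzero coefficient in $P$. Throughout the paper,
\[
1<p,q<\infty,\qquad \frac1r=\frac1p+\frac1q .
\]

For $n=1$ and $P(t)=t$, the first bounds for $H_{P,Q}$ are due to Li \cite{Li} and Lie \cite{Lie}. Li and Xiao \cite{LX} proved that if $Q$ has no linear term, then both operators map $L^p\times L^q$ to $L^r$ for $r>\frac{d-1}{d}$, uniformly in the coefficients. They showed that this index is sharp, and asked what happens in higher dimensions. Multilinear versions on the line are in \cite{HuL,GLZ}. In the plane, Christ, Durcik and Roos \cite{CDR} treated $P(t)=(t,0)$, $Q(t)=(0,t^2)$, with $r\ge1$ for the maximal function and $1\le r<2$ for the Hilbert transform. Hsu and Lin \cite{HL} extended this to wide classes of plane curves. To our knowledge, the optimal lower index has not been found for any pair that does not reduce to one dimension. We prove that the index of Li and Xiao persists in every dimension.

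\begin{theorem}\label{thmM}
Suppose that $S(P)\cap S(Q)=\emptyset$, and let $D=\#S(P)+\#S(Q)$. If $r>\frac{D-1}{D}$, then
\[
\|M_{P,Q}(f,g)\|_r\le C\|f\|_p\|g\|_q .
\]
The constant depends only on $d,p,q$, and not on $n$ or on the coefficients.
\end{theorem}

\begin{theorem}\label{thmH}
For $P,Q$ as in Theorem \ref{thmM} and $\frac{D-1}{D}<r<2$, the same uniform estimate holds for $H_{P,Q}$.
\end{theorem}

Since $D\le d$, these theorems cover $r>\frac{d-1}{d}$ when $P(t)=tv$ for a vector $v$ and $Q$ is any curve in $\R^n$ without linear term. The condition $r<2$ enters only through Kova\v c's theorem on the twisted paraproduct \cite{Ko}, as it does in \cite{CDR}. For $D=2$ the lower bound on $r$ is automatic, and we obtain the following.

\begin{theorem}\label{thmplane}
Let $a\ne b$ be positive integers. The triangular Hilbert transform
\[
\mathrm{p.v.}\int_\R f(x-t^a,y)\,g(x,y-t^b)\,\frac{dt}{t}
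\]
maps $L^p(\R^2)\times L^q(\R^2)$ to $L^r(\R^2)$ for all $\frac12<r<2$. The corresponding maximal function does so for all $r>\frac12$.
\end{theorem}

The next statement extends the example in \cite{LX}.

\begin{theorem}\label{thmsharp}
Let $S_1=\{a\}$, let $S_2\not\ni a$ be a nonempty finite set of positive integers, and let $D=1+\#S_2$. There are $P,Q$ with $S(P)=S_1$ and $S(Q)=S_2$ such that $M_{P,Q}$ is unbounded whenever $r<\frac{D-1}{D}$. If $a$ is odd, so is $H_{P,Q}$.
\end{theorem}

On the line, estimates below $r=1$ come from the change of variables $(x,t)\mapsto(x-P(t),x-Q(t))$. In $\R^n$ this map has an image of codimension $n-1$, and a problem of Kakeya type appears. The main new ingredient here is a sharp covering lemma for the incidences between a set and the translates of a curve (Lemma \ref{cover}). Its proof combines the high-low method \cite{GSW} with a weighted form of refined decoupling, in the spirit of \cite{GIOW,CLPY}. Decoupling was applied to averages over curves in \cite{BGHS,KLO} and to restricted projections in \cite{GGW}, and we borrow from these papers the use of moment curves of lower degree. A related estimate in $\R^3$ is the $SL_2$ Kakeya inequality of \cite{GHO}. We also need a smoothing inequality for curves in $\R^n$ (Lemma \ref{smooth}). We prove it by the degree lowering method of Peluse and Prendiville \cite{Pe,PP}, which was used in \cite{KMPWW} when each function is translated along a single line.

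The hypothesis on the monomials cannot simply be dropped. For $P(t)=(t,0)$ and $Q(t)=(0,t)$, taking $f=g$ to be the indicator of $\{|x+y|\le\delta,\ |x|\le 10\}$ shows that $M_{P,Q}$ is unbounded for every $r<1$. For this flat pair at $p=q=3$, see \cite{OA}. We do not treat the endpoint $r=\frac{D-1}D$, nor the discrete operators studied in \cite{KMT}.

\section{Main structure of the proof}

We write $X\lesssim Y$ for $X\le CY$, and $e(t)=e^{2\pi it}$. The positive constants $c,C$ may change from line to line. Functions on Euclidean space are taken bounded and compactly supported.

Put $S_1=S(P)$ and $S_2=S(Q)$. Write the points of $\R^D=\R^{S_1}\times\R^{S_2}$ as $z=(x,y)$, and let
\[
\gamma_i(t)=\sum_{j\in S_i}t^je_j,\qquad i=1,2 .
\]
It is enough to prove Theorems \ref{thmM} and \ref{thmH} for the pair $(-\gamma_1,-\gamma_2)$, with bounds independent of truncations in $t$. Indeed, there is a linear map $\pi:\R^D\to\R^n$ with $\pi\gamma_1=-P$ and $\pi\gamma_2=-Q$. Apply the truncated inequality in $\R^D$ to $f(w+\pi z)$ and $g(w+\pi z)$, restricted to a large ball in $z$. Raise it to the power $r$, integrate in $w\in\R^n$ using H\"older's inequality, and let the radius tend to infinity. This gives the inequality in $\R^n$ with the same constant. For each $d$ there are only finitely many pairs $(S_1,S_2)$, so uniformity follows.

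Fix a real $\chi\in C_c^\infty(\R\setminus\{0\})$, and define
\begin{align*}
T_k(f,g)(z)&=\int f(z+\gamma_1(2^{-k}t))\,g(z+\gamma_2(2^{-k}t))\chi(t)\,dt,\\
\mu^i_kf(z)&=\int f(z+\gamma_i(2^{-k}t))\chi(t)\,dt.
\end{align*}
The dilations $z_j\mapsto2^{-kj}z_j$ permute these operators. A \emph{box of generation $k$} in $\R^{S_i}$ is a dyadic box with sides $2^{-kj}$, $j\in S_i$. Fix a function in $C_c^\infty(\R^{S_i})$ of integral one. Let $\Phi^i_k$ be convolution, in the variables of $\R^{S_i}$, with its $L^1$ normalized dilate of generation $k$. Set
\begin{align*}
U^{i,0}_{k,t}f(z)&=\Phi_k^if(z+\gamma_i(2^{-k}t))-\Phi^i_kf(z),\\
U^{i,l}_{k,t}f(z)&=(\Phi^i_{k+l}-\Phi^i_{k+l-1})f(z+\gamma_i(2^{-k}t)),\qquad l\ge1,\\
T_k^{l_1,l_2}(f,g)&=\int U^{1,l_1}_{k,t}f\cdot U^{2,l_2}_{k,t}g\ \chi(t)\,dt .
\end{align*}
Telescoping gives
\begin{equation}\label{decomp}
T_k(f,g)=\sum_{l_1,l_2\ge0}T_k^{l_1,l_2}(f,g)+\Phi^1_kf\,\mu^2_kg+\mu_k^1f\,\Phi^2_kg-\Big(\int\chi\Big)\Phi^1_kf\,\Phi^2_kg .
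\end{equation}
Let
\[
B^{l_1,l_2}(f,g)=\sum_{k\in\Z}|T^{l_1,l_2}_k(f,g)|,\qquad l=\max(l_1,l_2).
\]
As in \cite{LX}, we combine one estimate that decays in $l$ with another that grows slowly.

\begin{proposition}\label{decay}
$\|B^{l_1,l_2}(f,g)\|_1\lesssim2^{-cl}\|f\|_2\|g\|_2$.
\end{proposition}

\begin{proposition}\label{growth}
If $r>\frac{D-1}D$ and $\eps>0$, then $\|B^{l_1,l_2}(f,g)\|_{r,\infty}\lesssim_\eps2^{\eps l}\|f\|_p\|g\|_q$.
\end{proposition}

The pairs $(1/p,1/q)$ with $r>\frac{D-1}D$ form an open convex set. Geometric means of the two propositions give a restricted weak type bound $O(2^{-cl})$ at each of its points. After linearizing the absolute values, the multilinear Marcinkiewicz theorem \cite{GK} upgrades this to strong type. Summing in $l_1,l_2$ we get:

\begin{theorem}\label{thmsum}
If $r>\frac{D-1}D$, then $\big\|\sum_{l_1,l_2\ge0}B^{l_1,l_2}(f,g)\big\|_r\lesssim\|f\|_p\|g\|_q$.
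\end{theorem}

The other terms in \eqref{decomp} are handled in Section \ref{secend}. The index $\frac{D-1}D$ comes from the following estimate at one scale. Let $J$ be a compact interval not containing $0$, and let $R$ be a power of two. Write $[z]$ for the vector obtained by rounding each coordinate of $z$ down to a multiple of $1/R$, and put
\[
T^R(f,g)(z)=\int_J\big|f(z+[\gamma_1(t)])\,g(z+[\gamma_2(t)])\big|\,dt .
\]

\begin{theorem}\label{single}
If $\frac{D-1}D<r<1$ and $\eps>0$, then $\|T^R(f,g)\|_r\lesssim_\eps R^\eps\|f\|_p\|g\|_q$.
\end{theorem}

Theorem \ref{single} and Propositions \ref{decay} and \ref{growth} are proved in Sections \ref{secsingle}, \ref{secdecay} and \ref{secgrowth}. They rest on Lemmas \ref{cover} and \ref{smooth}, whose proofs occupy Sections \ref{seccover}--\ref{secsmooth}.

\section{The single scale estimate}\label{secsingle}

\begin{lemma}\label{cover}
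Let $D\ge2$, and let $\gamma$ be a polynomial curve in $\R^D$ such that $\gamma',\dots,\gamma^{(D)}$ are linearly independent at every point of a compact interval $J$. Let $G$ be a finite union of dyadic cubes of side $1/R$, and let $a,\eps>0$. Then
\[
I=\{(u,t)\in\R^D\times J:\ u+\gamma(t)\in G\}
\]
is a union $I'\cup I''$ with the following properties.
\begin{enumerate}
\item $I'$ can be covered by balls of $\R^{D+1}$ whose radii $\rho_i$ satisfy $\sum_i\rho_i^D\le C R^\eps a^{1-D}|G|$.
\item $|\{t:(u,t)\in I''\}|\le CR^\eps a$ for every $u$.
\end{enumerate}
Here $C$ depends only on $\gamma$, $J$ and $\eps$.
\end{lemma}

\subsection{Proof of Theorem \ref{single}}
Let $T(f,g)(z)=\int_Jf(z+\gamma_1(t))g(z+\gamma_2(t))\,dt$ and $r_0=\frac{D-1}D$. Since $S_1\cap S_2=\emptyset$, the Wronskian of $(\gamma_2-\gamma_1)'$ is a nonzero monomial. So Lemma \ref{cover} applies to $\gamma=\gamma_2-\gamma_1$.

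Let $F,G$ be finite unions of dyadic cubes of side $1/R$. The Lipschitz map $(u,t)\mapsto u-\gamma_1(t)$ sends $I'$ into a set of measure $O(R^\eps a^{1-D}|G|)$. For $z$ outside this set,
\[
T(\Id_F,\Id_G)(z)\le\int_J\Id_F(z+\gamma_1(t))\,\Id_{I''}(z+\gamma_1(t),t)\,dt .
\]
The right side has integral $O(R^\eps a|F|)$. Hence
\[
|\{T(\Id_F,\Id_G)>\lambda\}|\lesssim R^\eps\big(a^{1-D}|G|+a\lambda^{-1}|F|\big).
\]
Choosing $a^D=\lambda|G|/|F|$ gives
\begin{equation}\label{rwt}
|\{T(\Id_F,\Id_G)>\lambda\}|\lesssim R^\eps\lambda^{-\beta}|F|^\theta|G|^{1-\theta}
\end{equation}
for $(\beta,\theta)=(r_0,r_0)$. By symmetry \eqref{rwt} holds for $(r_0,1-r_0)$, and by Chebyshev's inequality for $(1,1)$ and $(1,0)$. So it holds whenever $r_0\le\beta\le1$ and $1-\beta\le\theta\le\beta$. As $p,q>1$, we may take $\theta=r/p$ and $\beta$ slightly less than $r$. Integrating over $\lambda\le|J|$, we obtain
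\begin{equation}\label{strong}
\|T(f,g)\|_r\lesssim_\eps R^\eps\|f\|_p\|g\|_q
\end{equation}
for $f=\Id_F$ and $g=\Id_G$.

Next let $f,g\ge0$ be constant on dyadic cubes of side $1/R$ and supported in a ball of bounded radius. Values of $f$ below $R^{-D}\|f\|_\infty$ can be raised to this level, at the cost of a constant factor in $\|f\|_p$. Then $f$ has $O(\log 2R)$ dyadic level sets, and the same goes for $g$. This proves \eqref{strong} for such functions. The support condition is removed by summing over unit cubes with H\"older's inequality.

Finally let $f,g$ be arbitrary. Fix $z_0$, let $\mathcal L=R^{-1}\Z^D$, and put
\[
f^\sharp=\sum_{n\in\mathcal L}|f(z_0+n)|\,\Id_{n+[0,2/R)^D}.
\]
Define $g^\sharp$ likewise. Then $T^R(f,g)(z_0+n)\le T(f^\sharp,g^\sharp)(z)$ for $z\in n+[0,1/R)^D$. By \eqref{strong},
\[
\sum_{n\in\mathcal L}T^R(f,g)(z_0+n)^r\lesssim R^{\eps}\Big(\sum_{n\in\mathcal L}|f(z_0+n)|^p\Big)^{r/p}\Big(\sum_{n\in\mathcal L}|g(z_0+n)|^q\Big)^{r/q}.
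\]
Integrate over $z_0\in[0,1/R)^D$ and use H\"older's inequality. \qed

\subsection{A counterexample}
We prove Theorem \ref{thmsharp} with $n=1$. Choose a nonzero polynomial $W=\sum_{j\in S_1\cup S_2}c_jt^j$ with $W'(1)=\dots=W^{(D-1)}(1)=0$. A Vandermonde determinant shows that every $c_j$ is nonzero. Let $P=c_at^a$ and $Q=P-W$, and take
\[
f=\Id_{[-\delta,\delta]},\qquad g=\Id_{[W(1)-C\delta,\,W(1)+C\delta]}.
\]
If $x=P(t_0)$ with $|t_0-1|\le\delta^{1/D}$, then $f(x-P(t))g(x-Q(t))=1$ for $|t-t_0|\le c\delta$. When $a$ is odd, this product vanishes for $t<1/2$. So the operators in question are at least $c\delta$ on a set of measure at least $c\delta^{1/D}$. Boundedness would give $\delta^{1+1/(Dr)}\lesssim\delta^{1/r}$, which forces $r\ge\frac{D-1}D$. \qed

\section{Decay from $L^2\times L^2$ to $L^1$}\label{secdecay}

For a function on the torus $\T^D$, let
\[
\|f\|_{(i)}^2=\sum_{\xi}|\hat f(\xi)|^2\Big(1+\sum_{j\in S_i}|\xi_j|\Big)^{-2}.
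\]

\begin{lemma}\label{smooth}
Let $\chi\ge0$ be smooth and supported in $(0,1)$. If $f_0,f_1,f_2$ are functions on $\T^D$ bounded by $1$, then
\[
\Big|\iint f_0(z)f_1(z+\gamma_1(t))f_2(z+\gamma_2(t))\chi(t)\,dt\,dz\Big|\lesssim\min_{i=1,2}\|f_i\|_{(i)}^c .
\]
\end{lemma}

We deduce Proposition \ref{decay}. The first step is the estimate
\begin{equation}\label{onescale}
\|T_k^{l_1,l_2}(f,g)\|_1\lesssim2^{-cl}\|f\|_2\|g\|_2 .
\end{equation}
By symmetry assume $l=l_1\ge1$. By dilation invariance we may fix one large $k$, so that all translations and kernels involved stay within a very small ball. By linearity and reflection we may assume that $\chi\ge0$ is supported on the positive axis.

Let $\Delta=\Phi^1_{k+l}-\Phi^1_{k+l-1}$. Its symbol is $O(\min(1,2^{-l}|\xi|))$, where $\xi$ is dual to $x$. We have $T_k^{l_1,l_2}(f,g)=T_k(\Delta f,g')$, where $g'$ is the convolution of $g$ with a measure of bounded mass, except for an extra term $-\mu^1_k\Delta f\cdot\Phi_k^2g$ when $l_2=0$. By van der Corput's lemma the symbol of $\mu_k^1$ is $O(|\xi|^{-1/d})$. So the extra term satisfies \eqref{onescale}.

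For $f,g$ supported in a small ball, periodization and Lemma \ref{smooth} give
\[
\|T_k(\Delta f,g)\|_1\lesssim2^{-cl}\|f\|_\infty\|g\|_\infty .
\]
On the other hand, $\|T_k(f,g)\|_1\le\langle|f|,A|g|\rangle$, where $A$ is an average along $\gamma_2-\gamma_1$. The part of $A$ at frequency $2^n$ has norm $O(2^{-n/d})$ on $L^2$, and norm $O(2^{nD})$ from $L^1$ to $L^\infty$. Hence $\|T_k(\Delta f,g)\|_1\lesssim\|f\|_{p_0}\|g\|_{p_0}$ for some $p_0<2$. Interpolating and summing over small cubes proves \eqref{onescale}.

Now write $f=\sum f_n$, where $\hat f_n$ is the restriction of $\hat f$ to $2^n\le\max_{j\in S_1}|\xi_j|^{1/j}<2^{n+1}$. Decompose $g$ in the same way using $S_2$. On these regions
\begin{equation}\label{symbol}
\text{the symbol of }U^{i,l_i}_{k,t}\text{ is }O(2^{-|n-k-l_i|}).
\end{equation}
The geometric mean of \eqref{onescale} and the bound that follows from \eqref{symbol} is
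\[
\|T_k^{l_1,l_2}(f_n,g_{n'})\|_1\lesssim2^{-cl}\,2^{-|n-k-l_1|/2-|n'-k-l_2|/2}\|f_n\|_2\|g_{n'}\|_2 .
\]
Summing in $k,n,n'$ with the Cauchy--Schwarz inequality proves Proposition \ref{decay}. \qed

\section{Summing the scales}\label{secgrowth}

We prove Proposition \ref{growth}. The operator $f\mapsto(U^{i,l_i}_{k,t}f)_k$ maps $L^2$ to $L^2(\ell^2)$ by \eqref{symbol}. Its $k$-th kernel is supported at generation $k$ and is smooth at generation $k+l_i$. So H\"ormander's condition for our dilations holds with constant $O(1+l)$, and the norm from $L^p$ to $L^p(\ell^2)$ is $O(1+l)$, uniformly for $t\in\operatorname{supp}\chi$. Consequently
\begin{equation}\label{banach}
\|B^{l_1,l_2}(f,g)\|_r\lesssim(1+l)^2\|f\|_p\|g\|_q\qquad\text{if }r\ge1 .
\end{equation}

Let $\frac{D-1}D<r<1$, $\|f\|_p=\|g\|_q=1$ and $\lambda>0$. Put $\alpha=\lambda^{r/p}$ and $\alpha'=\lambda^{r/q}$. Following Bernicot \cite{Ber}, we decompose fiber by fiber. For each $y$, select the maximal boxes $V\subset\R^{S_1}$ on which $|f(\cdot,y)|^p$ has average greater than $\alpha^p$. This gives $f=f^0+b$ with $b=\sum_nb_n$, where $b_n(\cdot,y)$ is supported on the selected boxes of generation $n$ and has mean zero on each. Moreover,
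\[
|f^0|\lesssim\alpha,\qquad\|f^0\|_p\lesssim1,\qquad\sum_n\|b_n\|_p^p\lesssim1,\qquad\sum_n\|b_n\|_1\lesssim\alpha\lambda^{-r}.
\]
Decompose $g=g^0+b'$ in the same way, in the variable $y$ and at height $\alpha'$. Let $E$ be the union of the sets $CV\times\{y\}$ and of the analogous sets for $g$. Then $|E|\lesssim\lambda^{-r}$.

Outside $E$, we have $U^{1,l_1}_{k,t}b_n=0$ for $n\le k$. For $n>k+l_1$, the cancellation of $b_n$ gains a factor $2^{k+l_1-n}$. Put
\[
\beta_k=\mathcal A_k\sum_{n>k}\min(1,2^{k+l-n})|b_n|,
\]
where $\mathcal A_k$ averages in $x$ over a centered, sufficiently enlarged box of generation $k+l_1$. The $b_n$ have disjoint supports, so
\begin{equation}\label{beta}
\sum_k\|\beta_k\|_p^p\lesssim1+l,\qquad\sum_k\|\beta_k\|_1\lesssim(1+l)\alpha\lambda^{-r}.
\end{equation}
Take $R=2^{dl}$. For $z\notin E$ and $t\in\operatorname{supp}\chi$,
\[
|U^{1,l_1}_{0,t}b(z)|\lesssim\beta_0(z+[\gamma_1(t)]),
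\]
because rounding moves only the $x$ coordinates, and by no more than the sides of a box of generation $l_1$. The dilated inequality holds for each $k$. Define $\beta_k'$ similarly from $b'$.

By Theorem \ref{single}, its dilates, and \eqref{beta},
\[
\int_{E^c}B^{l_1,l_2}(b,b')^r\lesssim R^\eps\sum_k\|\beta_k\|_p^r\|\beta_k'\|_q^r\lesssim R^\eps(1+l).
\]
Since $|g^0|\lesssim\alpha'$ and $\alpha\alpha'=\lambda$,
\[
\int_{E^c}B^{l_1,l_2}(b,g^0)\lesssim\alpha'\sum_k\|\beta_k\|_1\lesssim(1+l)\lambda^{1-r},
\]
and the same holds for $(f^0,b')$. Lastly, \eqref{banach} with exponents $p/r$ and $q/r$ gives
\[
\int B^{l_1,l_2}(f^0,g^0)\lesssim(1+l)^2(\alpha\alpha')^{1-r}=(1+l)^2\lambda^{1-r}.
\]
Chebyshev's inequality now yields $|\{B^{l_1,l_2}(f,g)>\lambda\}|\lesssim R^\eps(1+l)^2\lambda^{-r}$. \qed

\section{Maximal functions and Hilbert transforms}\label{secend}

For Theorem \ref{thmM}, take $\chi\ge0$ equal to $1$ on $\frac12\le|t|\le1$. The maximal function is then at most $C\sup_kT_k(|f|,|g|)$. The operators $\sup_k|\Phi^i_kf|$ and $\sup_k|\mu_k^if|$ are bounded on $L^p$ for $p>1$ \cite{SW}. So \eqref{decomp}, Theorem \ref{thmsum} and H\"older's inequality finish the proof.

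For Theorem \ref{thmH}, take $\chi$ odd with $\sum_k2^k\chi(2^kt)=1/t$. By \eqref{decomp}, Theorem \ref{thmsum} and symmetry, it remains to bound
\[
\Pi=\sum_{k_0\le k<k_1}\Phi_k^1f\cdot\mu^2_kg
\]
uniformly in $k_0,k_1$. Let $\E_k^i$ be the conditional expectation on boxes of generation $k$ in $\R^{S_i}$, and let $\mathbb D_k=\E^2_{k+1}-\E_k^2$. Put $G_k=\sum_{k_0\le n<k}\mu_n^2g$ and $\tilde g=G_{k_1}$. We use the following known bounds, valid for $1<p,q<\infty$:
\begin{gather}
\|\tilde g\|_q+\Big\|\Big(\sum_n|\mu^2_ng|^2\Big)^{1/2}\Big\|_q\lesssim\|g\|_q,\label{DR}\\
\Big\|\Big(\sum_k|\Phi^i_kf-\E^i_kf|^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_p.\label{JSW}
\end{gather}
See \cite{SW,DR} for the first and \cite[Section 3]{JSW} for the second. For $k_0\le k\le k_1$ we have
\[
G_k-\Phi_k^2\tilde g=\sum_{k_0\le n<k}(1-\Phi^2_k)\mu^2_ng-\sum_{k\le n<k_1}\Phi_k^2\mu^2_ng .
\]
The terms with $n-k=i$ define an operator into $L^2(\ell^2)$ of norm $O(2^{-c|i|})$, because the symbol of $\mu_0^2$ is $O(\min(|\xi|,|\xi|^{-1/d}))$. Its norm into $L^q(\ell^2)$ is $O(1)$, by \eqref{DR} and the Fefferman--Stein inequality. Interpolation and \eqref{JSW} show that the sequence $\eta_k=G_k-\E^2_k\tilde g$ has norm $O(\|g\|_q)$ in $L^q(\ell^2)$. Now
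\[
\Pi=\sum_k\Phi_k^1f\,(\eta_{k+1}-\eta_k)+\sum_k(\Phi_k^1f-\E_k^1f)\,\mathbb D_k\tilde g+\sum_k\E^1_kf\,\mathbb D_k\tilde g .
\]
The first sum, after summation by parts, and the second sum are bounded by products of square functions and maximal functions.

For the third sum we use \cite[Theorem 1]{Ko}. It states that $\sum_i(\E^{(1)}_iF)(\E^{(2)}_{i+1}-\E_i^{(2)})G$, formed with the usual dyadic filtrations in the two variables of $\R^2$, maps $L^p\times L^q$ to $L^r$ for $r<2$. To reduce to it, replace $\tilde g$ by $(\E^2_{k_1}-\E^2_{k_0})\tilde g$ and work on one product of boxes of generation $k_0$. Each generation reveals $n_1$ binary digits of $x$ and $n_2$ of $y$, where $n_i=\sum_{j\in S_i}j$. In every generation, insert $n_2$ dummy digits before those of $x$, and $n_1$ dummy digits after those of $y$. The usual dyadic paraproduct on $[0,1)^2$ is then exactly our sum. Adding over the boxes with H\"older's inequality proves Theorem \ref{thmH}. Theorem \ref{thmplane} is a special case of Theorems \ref{thmM} and \ref{thmH}. \qed

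\section{Proof of Lemma \ref{cover}}\label{seccover}

We may assume $J=[0,1]$ and $a<1$. Fix an integer $m\ge1$. After enlarging $R$ by a factor at most $2^m$, we may assume $R=K^m$, where $K\ge2$ is a power of two. In this section and the next, implicit constants may depend on $\gamma$ and $m$. We write $X\lessapprox Y$ if $X\lesssim K^CY$ with $C$ \emph{depending only on $D$}. Since $m$ is arbitrary, it suffices to prove the two bounds of the lemma with $\lessapprox$ in place of the factor $CR^\eps$. Note that $(\log R)^{C_m}\lessapprox1$.

The idea is to average $\Id_G$ over boxes adapted to the curve, and to choose for each $u$ the boxes that produce the most incidences. Enlarging these boxes then loses most of the incidences, which forces two functions to have large high frequency parts. We estimate one by Plancherel's theorem and the other by decoupling.

\subsection{Shapes}

\begin{definition}
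A \emph{shape} is a vector $s\in\Z^D$ with $s_D\le m$ whose increments $\sigma_j=s_j-s_{j-1}$, where $s_0=0$, satisfy $0\le\sigma_j\le\sigma_1$ for $1\le j\le D$. We put $|s|=\sum s_j$, $\delta_j=K^{-s_j}$, $\sigma_{D+1}=0$, and
\[
A_{s,t}z=\sum_{j=1}^D\delta_jz_j\gamma^{(j)}(t),\qquad\mathcal N(s)=\{2\le j\le D:\sigma_j>\sigma_{j+1}\}.
\]
\end{definition}

We write $s'<s$ if $s'_j\le s_j$ for all $j$ and $s'\neq s$. For a set $E$ of indices, let $e_E=\sum_{j\in E}e_j$. If $E\subset\mathcal N(s)$, then $s-e_E$ is again a shape.

For a shape we have $\delta_1\ge\dots\ge\delta_D$ and $\delta_1\delta_j\le\delta_{j+1}$. So Taylor's formula of order $D$ gives
\begin{equation}\label{taylor}
\|A_{s,t}^{-1}A_{s,t'}\|+|A_{s,t}^{-1}(\gamma(t')-\gamma(t))|\lesssim(1+|t-t'|/\delta_1)^{D+1}.
\end{equation}
For $\zeta=(u,t)$ and $\zeta'=(u',t')$ in $\R^D\times J$, let
\[
\varrho_s(\zeta,\zeta')=1+|t-t'|/\delta_1+|A_{s,t}^{-1}(u-u')| .
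\]
By \eqref{taylor},
\begin{equation}\label{quasi}
\varrho_s(\zeta',\zeta)\lesssim\varrho_s(\zeta,\zeta')^{D+2},\qquad\varrho_s(\zeta,\zeta'')\lesssim\varrho_s(\zeta,\zeta')^{D+1}\varrho_s(\zeta',\zeta'').
\end{equation}
Also $\varrho_{s'}\le\varrho_s$ if $s'<s$. We call a positive function $h$ \emph{$s$-tempered} if $h(\zeta')/h(\zeta)$ and its reciprocal are $O(\varrho_s(\zeta,\zeta')^{C_m})$.

\subsection{Densities}
We may assume that $G$ is \emph{uniform}: for each $0\le i\le m$, its densities in the dyadic cubes of side $K^{-i}$ that it meets differ by a factor at most $2$. To see this, split $G$ according to its dyadic density in the cubes of side $K/R$. Split each part according to its density in the cubes of side $K^2/R$, and so on. Each step keeps the smaller cubes intact, so this produces $\lessapprox1$ uniform sets.

Let $\nu_s=4^{|s|}D$ and
\[
g_s(u,t)=\int\Id_G(u+\gamma(t)+A_{s,t}z)\,(1+|z|^2)^{-\nu_s}\,dz .
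\]
By \eqref{taylor}, \eqref{quasi} and a change of variables, $g_s(\zeta')/g_s(\zeta)$ and its reciprocal are $O(\varrho_s(\zeta,\zeta')^{2(D+2)^2\nu_s})$. On $I$ we have $R^{-D}\lesssim g_s\lesssim1$. Hence $I$ splits into $\lessapprox1$ classes, on each of which every $g_s$ is within a factor $2$ of a constant $\alpha_s$.

Fix one class $I_0$. If the section $\{t:(u,t)\in I_0\}$ has measure less than $a$, we put it into $I''$. This ensures (2). It remains to cover the part of $I_0$ over the set $U_0$ of the remaining points $u$.

Changing variables in $g_s$ shows that
\begin{equation}\label{alpha}
\alpha_{s'}\gtrsim K^{|s'|-|s|}\alpha_s\qquad\text{if }s'<s.
\end{equation}
For $s=(i,\dots,i)$, the number $\alpha_s$ is comparable to the density of $G$ in the cubes of side $K^{-i}$ that it meets. In particular $\alpha_{(m,\dots,m)}\approx1$. Define
\[
h_s(\zeta)=\Big(\inf_{\zeta'\in I_0}\varrho_s(\zeta,\zeta')\Big)^{-4(D+2)^2\nu_s},\qquad\ell_s(u)=\int_Jh_s(u,t)\,dt,\qquad b_s=\alpha_s\ell_s .
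\]
The function $h_s$ is $s$-tempered, is at most $1$, and equals $1$ on $I_0$. Moreover $h_s^{1/2}\alpha_s\lesssim g_s\lesssim h_s^{-1/2}\alpha_s$. For $s'<s$ we have $h_s^{1/2}\le h_{s'}^2$, and therefore
\begin{equation}\label{gh}
h_s\le h_{s'},\qquad\alpha_sh_s\lesssim g_sh_{s'}^2,\qquad g_{s'}h_{s'}^2\lesssim\alpha_{s'}h_{s'} .
\end{equation}

Suppose that $E\ne\emptyset$, that $s$ and $s'=s-e_E$ are shapes, and that $\Psi\ge0$ is bounded and rapidly decreasing on $\R^E\subset\R^D$. Then
\begin{align}
\int_{\R^E}g_s(u+A_{s',t}y,t)\Psi(y)\,dy&\lesssim g_{s'}(u,t),\label{avg}\\
\alpha_s\int_{\R^E}h_s(u+A_{s',t}y,t)\Psi(y)\,dy&\lesssim\alpha_{s'}h_{s'}(u,t).\label{avh}
\end{align}
Indeed, write $A_{s',t}y+A_{s,t}z=A_{s',t}z'$. The left side of \eqref{avg} integrates $\Id_G$ against the following density in $z'$:
\[
\int_{\R^E}\Psi(z'_E-z_E/K)\,(1+|z_E|^2+|z'_{E^c}|^2)^{-\nu_s}\,dz_E .
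\]
This is $O((1+|z'|^2)^{-\nu_{s'}})$, since $\nu_s-\nu_{s'}>D$. Then \eqref{avh} follows from \eqref{gh}, \eqref{avg} and the temperedness of $h_{s'}$.

We also claim that
\begin{equation}\label{tangent}
b_s\lesssim b_{s-e_1}\qquad\text{if $s$ and $s'=s-e_1$ are both shapes.}
\end{equation}
Divide $J$ into intervals $\theta=[t_0,t_0+K\delta_1]$. Because $s'$ is a shape, $K\delta_1\delta_j\le\delta_{j+1}$ for $j\ge1$ and $(K\delta_1)^j\le\delta_j$ for $j\ge2$. So for $t\in\theta$, Taylor's formula gives
\[
\|A_{s,t_0}^{-1}A_{s,t}\|+\big|A_{s,t_0}^{-1}\big(\gamma(t)-\gamma(t_0)-(t-t_0)\gamma'(t_0)\big)\big|\lesssim1 .
\]
Thus $g_s(u,t)\lesssim g_s(u+(t-t_0)\gamma'(t_0),t_0)$. By \eqref{avg}, $\int_\theta g_s(u,t)\,dt\lesssim|\theta|\,g_{s'}(u,t_0)$. Since $h_{s'}(u,\cdot)$ is comparable to a constant on $\theta$, \eqref{gh} gives $\alpha_s\int_\theta h_s\lesssim\alpha_{s'}\int_\theta h_{s'}$. Summing over $\theta$ proves \eqref{tangent}.

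\subsection{Choice of a shape}
Let $\Xi$ be a large constant depending on $\gamma$ and $m$. For $u\in U_0$, choose a shape $s=s(u)$ that maximizes $\Xi^{-|s|}b_s(u)$. Then
\begin{equation}\label{max}
b_{s'}(u)\le\Xi^{-1}b_s(u)\quad\text{for }s'<s,\qquad b_{s'}(u)\lesssim b_s(u)\quad\text{for all }s'.
\end{equation}
Taking $s'=(m,\dots,m)$ gives $b_s(u)\gtrsim a$. By \eqref{tangent}, if $\Xi$ is large then $s-e_1$ is not a shape.

Fix $s$ and a dyadic number $\ell$ such that
\[
U=\{u\in U_0:\ s(u)=s,\ \ell\le\ell_s(u)<2\ell\}
\]
is nonempty. Put $b=\alpha_s\ell$, so that $a\lesssim b\lesssim1$. It suffices to cover $I_0\cap(U\times J)$ by balls with
\begin{equation}\label{goal}
\sum_i\rho_i^D\lessapprox b^{1-D}|G|,
\end{equation}
because the sum over $\ell$ is geometric and there are $O(1)$ shapes.

If $s_1\le2D$, then $|s|\le2D^3$, and $b\lesssim\alpha_s\lessapprox\alpha_0$ by \eqref{alpha}. So $G$ meets $\lessapprox|G|/b$ unit cubes. Then all of $I$ is covered by $\lessapprox|G|/b$ unit balls, and \eqref{goal} holds.

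From now on let $s_1>2D$. Put
\[
s^\circ=(s_D,\dots,s_D),\qquad\Omega=\bigcup_{\zeta'\in I_0}\{\zeta:\varrho_s(\zeta,\zeta')\le2\}.
\]
Let $\psi$ be an even Schwartz function with $\hat\psi=1$ on $[-1,1]$, and define
\[
L_jh(u,t)=\int h(u+K\delta_jy\,\gamma^{(j)}(t),t)\,\psi(y)\,dy .
\]
The multiplier of $1-L_j$ vanishes where $|\xi\cdot\gamma^{(j)}(t)|\le1/(K\delta_j)$.

\subsection{An $L^2$ estimate}
Since $s-e_1$ is not a shape, $\max_{j\ge2}\sigma_j\ge s_1-1>0$. Let $j$ be the largest index at which this maximum is attained. Then $j\in\mathcal N(s)$ and $\delta_j/\delta_{j-1}\le K\delta_1$.

Let $s'=s-e_j$. From \eqref{max} and $h_s\le h_{s'}$ we get $\alpha_{s'}\le\Xi^{-1}\alpha_s$. On $\Omega$ we have $g_s\approx\alpha_s$, while $|L_jg_s|\lesssim g_{s'}\approx\alpha_{s'}$ by \eqref{avg}. So $|(1-L_j)g_s|\gtrsim\alpha_s$ on $\Omega$ if $\Xi$ is large.

For fixed $t$, the function $(1-L_j)g_s$ is obtained from $\Id_G$ by a Fourier multiplier. The Fourier transform of $(1+|z|^2)^{-\nu_s}$ decreases rapidly. So, with $\phi(t)=\xi\cdot\gamma(t)$, the square of this multiplier is at most a constant times
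\[
(1+\delta_D^2|\xi|^2)^{-D}\,(1+\delta_{j-1}|\phi^{(j-1)}(t)|)^{-2}\,\Id_{\{|\phi^{(j)}(t)|\ge1/(K\delta_j)\}} .
\]
The polynomial $\phi^{(j-1)}$ has $O(1)$ intervals of monotonicity. Changing variables on each, we see that the product of the last two factors has integral $O(K\delta_j/\delta_{j-1})=O(K^2\delta_1)$ in $t$. By Plancherel's theorem,
\begin{equation}\label{L2}
\alpha_s^2|\Omega|\lessapprox\delta_1\int|\widehat{\Id_G}(\xi)|^2(1+\delta_D^2|\xi|^2)^{-D}\,d\xi\lesssim\delta_1\alpha_{s^\circ}|G| .
\end{equation}
The last step holds because the kernel of $(1+|\xi|^2)^{-D}$ is bounded and decays exponentially, and $G$ is uniform.

\subsection{Completion of the proof}
The following lemma is proved in Section \ref{secdec}.

\begin{lemma}\label{dec}
Let $s$ be a shape and $\lambda_j=1/\delta_j$. Let $w$ be a bounded positive function on $\R^D\times J$ such that, for all $z$,
\begin{equation}\label{wconst}
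w(u+K^{2D}A_{s,t}z,t)\lesssim(1+|z|)^{C_m}w(u,t).
\end{equation}
Suppose that $|f|\lesssim w$, and that on the Fourier support of $f(\cdot,t)$
\[
|\xi\cdot\gamma^{(j)}(t)|\le\lambda_j\ \text{ for all }j,\qquad|\xi\cdot\gamma^{(j)}(t)|\ge\lambda_j/K\ \text{ for }j\in\mathcal N(s).
\]
Then $F=\int_Jf(\cdot,t)\,dt$ and $W=\int_Jw(\cdot,t)\,dt$ satisfy
\[
\int|F|^{2D-2}\,W^{2-D}\,du\lessapprox\frac{\lambda_1}{\lambda_D}\iint w^D\,du\,dt .
\]
\end{lemma}

Let $s''$ be the shape with increments $\max(\sigma_j-2D,0)$. Then $s''_j\le s_j-2D$ for all $j$, and $|s|-|s''|\le2D^3$. So $w=h_{s''}$ satisfies \eqref{wconst}. By \eqref{alpha} and \eqref{max}, $W=\ell_{s''}\lessapprox\ell$ on $U$.

Choose a maximal family of points $\zeta_i\in I_0$ for which the subsets $\{\varrho_s(\cdot,\zeta_i)\le2\}$ of $\Omega$ are disjoint. By \eqref{quasi}, the set where $\inf_{\zeta'\in I_0}\varrho_{s''}(\cdot,\zeta')\le\Lambda$ is covered by the sets $\{\varrho_{s''}(\cdot,\zeta_i)\le C\Lambda^{D+1}\}$, for any $\Lambda\ge1$. Its measure is therefore $\lessapprox\Lambda^{(D+1)^2}|\Omega|$. It follows that
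\begin{equation}\label{wint}
\iint w^D\le\iint w\lessapprox|\Omega| .
\end{equation}

Let $\varphi\ge0$ be a nonzero Schwartz function with $\hat\varphi$ supported in $[-1,1]^D$. Put
\[
\tilde h(u,t)=\int h_s(u+A_{s,t}z,t)\varphi(z)\,dz,\qquad f=\prod_{j\in\mathcal N(s)}(1-L_j)\,\tilde h .
\]
Then $\tilde h\approx h_s$, and $f$ has the Fourier support required in Lemma \ref{dec}. Since $h_s\le w$, \eqref{wconst} gives $|f|+\delta_D|\nabla_uf|\lesssim w$. Expand the product defining $f$ and use \eqref{avh} and \eqref{max}. For $u\in U$ and $\Xi$ large,
\[
\alpha_s|F(u)|\ge c\,b_s(u)-C\sum_{\emptyset\ne E\subset\mathcal N(s)}b_{s-e_E}(u)\gtrsim b_s(u).
\]
Thus $|F|\gtrsim\ell$ on $U$.

Let $u_1,\dots,u_n$ be a maximal $\delta_D$-separated subset of $U$. On $B(u_i,\delta_D)$ we have $W\lessapprox\ell$ and $|\nabla F|\lessapprox\ell/\delta_D$. Hence $|F|\gtrsim\ell$ on a concentric ball of radius $\gtrapprox\delta_D$. By Lemma \ref{dec}, \eqref{wint} and \eqref{L2},
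\begin{equation}\label{count}
n\,\delta_D^D\,\ell^D\lessapprox\frac{\delta_D}{\delta_1}|\Omega|\lessapprox\delta_D\,\alpha_s^{-2}\alpha_{s^\circ}|G| .
\end{equation}

If $(u,t)\in I_0$ and $|u-u_i|\le\delta_D$, then $h_{s^\circ}(u_i,t')\gtrsim1$ for $|t'-t|\le\delta_D$. So the part of $I_0$ over $B(u_i,\delta_D)$ is covered by $O(\ell_{s^\circ}(u_i)/\delta_D)$ balls of radius $2\delta_D$. By \eqref{max}, $\ell_{s^\circ}(u_i)\lesssim b/\alpha_{s^\circ}$. With \eqref{count}, these balls satisfy
\[
\sum\rho_i^D\lesssim n\,\delta_D^{D-1}\frac{b}{\alpha_{s^\circ}}\lessapprox\ell^{-D}\alpha_s^{-2}b\,|G|=\alpha_s^{D-2}\,b^{1-D}|G| .
\]
Since $\alpha_s\lesssim1$ and $D\ge2$, this proves \eqref{goal}. \qed

\section{Proof of Lemma \ref{dec}}\label{secdec}

In this section $p=2D-2$. We use the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG} in the following form. Let $\Gamma(x)=(x,x^2/2!,\dots,x^n/n!)$, and divide $[-1,0]$ into $K$ equal intervals $\theta$. Suppose that $G_\theta$ has Fourier support in
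\begin{equation}\label{box}
\Big\{\Gamma(x)+\sum_{i=1}^ny_i\Gamma^{(i)}(x):\ x\in\theta,\ |y_i|\le CK^{-i}\Big\}.
\end{equation}
Then
\begin{equation}\label{BDG}
\Big\|\sum_\theta G_\theta\Big\|_{L^p(\R^n)}^p\lesssim_{\eps}K^{\eps+\max(0,\,\frac p2-\frac{n(n+1)}2)}\Big(\sum_\theta\|G_\theta\|_p^2\Big)^{p/2}.
\end{equation}
See \cite[Theorem 1.2 and Lemma 3.6]{GLYZ} for the exponent $n(n+1)$. The other exponents follow by the usual interpolation with $2$ and $\infty$.

For each $j\in\mathcal N(s)$, apply to $f(\cdot,t)$ a smooth partition of unity at scale $K^{-2D}$ in the variable $\delta_j\,\xi\cdot\gamma^{(j)}(t)$. This gives $\lessapprox1$ pieces, each still $O(w)$ by \eqref{wconst}. So we may assume that on the Fourier support
\begin{equation}\label{cj}
|\xi\cdot\gamma^{(j)}(t)-c_j|\le K^{-2D}\lambda_j,\qquad|c_j|\ge\lambda_j/(2K),\qquad j\in\mathcal N(s),
\end{equation}
where $c_j$ does not depend on $t$.

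For an interval $\tau\subset J$, let $F_\tau$ and $W_\tau$ be the integrals of $f$ and $w$ over $t\in\tau$. Put
\[
Y_\tau=\int|F_\tau|^pW_\tau^{2-D},\qquad\Lambda(\rho)=\max_{j}\lambda_j\rho^j .
\]
Let $|\tau|=\rho=K^{-i}$ with $0\le i<m$, and divide $\tau$ into $K$ equal intervals $\tau'$. We claim that
\begin{equation}\label{step}
Y_\tau\lesssim K^{D+1/m}\,\frac{\Lambda(\rho/K)}{\Lambda(\rho)}\sum_{\tau'}Y_{\tau'},
\end{equation}
apart from $O_D(1)$ values of $i$, for which an extra factor $K^D$ is needed.

The claim implies the lemma. We have $\Lambda(1)=\lambda_D$ and $\Lambda(1/R)=\lambda_1/R$. If $|\tau|=1/R$, then $Y_\tau\lesssim\int W_\tau^D\le R^{1-D}\int_\tau\int w^D$. So $m$ applications of \eqref{step} give
\[
Y_J\lessapprox R^D\,\frac{\lambda_1}{R\lambda_D}\,R^{1-D}\iint w^D=\frac{\lambda_1}{\lambda_D}\iint w^D .
\]

To prove the claim, note first that H\"older's inequality gives
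\[
|F_\tau|^pW_\tau^{2-D}\le\Big(\sum_{\tau'}\big(|F_{\tau'}|^pW_{\tau'}^{2-D}\big)^{1/D}\Big)^D .
\]
Hence $Y_\tau\le K^{D-1}\sum Y_{\tau'}$. Since $\Lambda(\rho/K)\ge K^{-D}\Lambda(\rho)$, this takes care of the exceptional $i$. The function $\log\Lambda$ is piecewise linear in $\log\rho$, with at most $D$ pieces. So for all but $O_D(1)$ values of $i$ we have $K^{2D}\rho\le1$, and there is an $N$ with
\begin{equation}\label{dominant}
\Lambda(\rho')=\lambda_N\rho'^N\qquad\text{for }K^{-2}\rho\le\rho'\le K^{2D}\rho .
\end{equation}
If $N=1$, then \eqref{step} is the inequality just proved.

Let $N\ge2$. By \eqref{dominant}, $K^{\sigma_{N+1}}<1/\rho\le K^{\sigma_N}$, so $N\in\mathcal N(s)$. Also $\kappa_j=\lambda_j\rho^{j-N}/|c_N|$ satisfies
\begin{equation}\label{kappa}
\kappa_j\lesssim K^{j-N}\ \ (j<N),\qquad\kappa_N\lesssim K,\qquad\kappa_j\lesssim K^{1-2D}\ \ (j>N).
\end{equation}
Let $t_0$ be the left endpoint of $\tau$, and put $v_n=c_N^{-1}\rho^{-n}\gamma^{(N-n)}(t_0)$ for $1\le n\le N-1$. For $t\in\tau$ and $x=(t_0-t)/\rho$, Taylor's formula at $t$ gives
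\[
v_n=\sum_{j=N-n}^D\frac{x^{j-N+n}}{(j-N+n)!}\,\frac{\rho^{j-N}}{c_N}\,\gamma^{(j)}(t)+O(\rho\,\kappa_D/\lambda_D).
\]
We draw two conclusions from this formula and \eqref{kappa}.

First, $|A_{s,t}^{-1}v_n|\lesssim K$. Write $z\cdot v=\sum z_nv_n$ for $z\in\R^{N-1}$. By \eqref{wconst}, the ratio $W_{\tau'}(u+z\cdot v)/W_{\tau'}(u)$ and its reciprocal are $O((1+|z|/K^{N-1})^{C_m})$.

Second, let $\xi$ lie in the Fourier support of $f(\cdot,t)$, so that $|\xi|\lesssim\lambda_D$. Using \eqref{cj} for the term $j=N$, we find that
\[
(\xi\cdot v_n)_{n=1}^{N-1}=\Gamma(x)+\sum_{j=1}^{N-1}O(K^{-j})\,\Gamma^{(j)}(x)+O(K^{1-2D}),
\]
where $\Gamma$ is the moment curve in $\R^{N-1}$. Thus, for fixed $u$, the functions $z\mapsto F_{\tau'}(u+z\cdot v)$ have Fourier supports of the form \eqref{box}.

This remains true after multiplication by $\varphi(z/K^{N-1})$, where $\varphi$ is a Schwartz function on $\R^{N-1}$ with $\hat\varphi$ compactly supported and $|\varphi|\ge1$ on the unit ball. Call the products $G_{\tau'}$. We apply \eqref{BDG} with $n=N-1$ and $\eps=1/m$, noting that
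\[
\max\Big(0,\ D-1-\frac{N(N-1)}2\Big)\le D-N .
\]
By H\"older's inequality,
\[
\Big(\sum_{\tau'}\|G_{\tau'}\|_p^2\Big)^{p/2}\le W_\tau(u)^{D-2}\sum_{\tau'}\|G_{\tau'}\|_p^p\,W_{\tau'}(u)^{2-D}.
\]
The first conclusion lets us move the weights inside the integrals. We obtain
\begin{multline*}
\int_{|z|\le K^{N-1}}\big(|F_\tau|^pW_\tau^{2-D}\big)(u+z\cdot v)\,dz\\
\lesssim K^{D-N+1/m}\sum_{\tau'}\int\frac{\big(|F_{\tau'}|^pW_{\tau'}^{2-D}\big)(u+z\cdot v)}{(1+|z|/K^{N-1})^{N}}\,dz .
\end{multline*}
Integration in $u$ gives \eqref{step}. \qed

\section{Proof of Lemma \ref{smooth}}\label{secsmooth}

By adding variables on which the functions do not depend, we may assume $S_1\cup S_2=\{1,\dots,d\}$. We may also assume $\chi\le1$. For $0\le k\le d$, let $\gamma_i^k$ consist of the first $k$ coordinates of $\gamma_i$. For functions $f_0,f_1,f_2$ on $\T^k$ bounded by $1$, and real measurable functions $\phi_{k+1},\dots,\phi_d$ on $\T^k$, put
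\[
\Lambda_k=\iint f_0(z)f_1(z+\gamma_1^k(t))f_2(z+\gamma^k_2(t))\,e\Big(\sum_{j>k}\phi_j(z)t^j\Big)\chi(t)\,dt\,dz .
\]
The norms $\|\cdot\|_{(i)}$ on $\T^k$ are formed with the indices in $S_i\cap[1,k]$. We prove two statements by induction on $k$:
\begin{itemize}
\item[(a)] $|\Lambda_k|\lesssim M^{-c}$ if $\max_j|\phi_j(z)|\ge M\ge1$ whenever $f_0(z)\ne0$;
\item[(b)] $|\Lambda_k|\lesssim\|f_i\|_{(i)}^c$ for $i=1,2$.
\end{itemize}
The lemma is (b) for $k=d$. For $k=0$, (a) is van der Corput's lemma and (b) is trivial.

Let $k\ge1$, and by symmetry let $k\in S_2$. Write $z=(w,v)\in\T^{k-1}\times\T$. Define
\[
\partial_hf(z)=f(z+he_k)\overline{f(z)},\qquad\|f\|_{U^s}^{2^s}=\int_{\T^s}\int_{\T^k}\partial_{h_1}\cdots\partial_{h_s}f\,dz\,dh .
\]
If $|b_i(z,h)|\le1$ and $b_i$ does not depend on $h_i$, then $s$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{GCS}
\Big|\iint f\big(z\pm(h_1+\dots+h_s)e_k\big)\prod_{i=1}^sb_i(z,h)\,dh\,dz\Big|\le\|f\|_{U^s}.
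\end{equation}

\subsection{Control by a Gowers norm}
We show that, for some $s\ge2$ depending only on $d$,
\begin{equation}\label{PET}
|\Lambda_k|\lesssim\|f_2\|_{U^s}^c .
\end{equation}
Apply the Cauchy--Schwarz inequality $d+1$ times in $t$, with $z$ fixed. This removes $f_0$ and the phase. It leaves the product of the functions $f_i(z+\gamma_i^k(t+\omega\cdot h))$ or their conjugates, over $\omega\in\{0,1\}^{d+1}$, averaged over $h\in[-1,1]^{d+1}$. If $k=1$, then $f_1$ can be absorbed into $f_0$ beforehand, and integration in $z$ gives \eqref{PET} with $s=d+2$.

For $k\ge2$ we use Bergelson's induction \cite{Be}. At every stage we have a finite family of polynomials $\mathbf p(t)$ with values in $\R^k$, whose coefficients are polynomials in parameters $h$, and an inequality
\begin{equation}\label{family}
|\Lambda_k|^C\lesssim\int\Big|\iint\prod_{\mathbf p}f_{\mathbf p,h}(z+\mathbf p(t))\,\chi_h(t)\,dt\,dz\Big|\,dh .
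\end{equation}
Here each parameter ranges over $[-1,1]$, $|f_{\mathbf p,h}|\le1$, and $\chi_h$ is a product of $\chi$ and some of its translates. Members whose difference does not depend on $t$ are merged. Degrees and leading coefficients refer to $t$. One member $\mathbf p_*$ carries the function $f_2$, and:
\begin{itemize}
\item[$(*)$] for every other member $\mathbf p$, the difference $\mathbf p_*-\mathbf p$ has positive degree, and its leading coefficient is $e_k$ times a nonzero polynomial in $h$.
\end{itemize}
This holds at the start, with $\mathbf p_*=\gamma_2^k(t)$.

Let $n=\max\deg(\mathbf p_*-\mathbf p)$ and suppose $n\ge2$. Take a member $\mathbf p_0$, the \emph{base}, with $\deg(\mathbf p_*-\mathbf p_0)=n$. Translate $z$ by $-\mathbf p_0(t)$ and apply the Cauchy--Schwarz inequality in $z$. This gives \eqref{family} for the family of all $\mathbf q(t)$ and $\mathbf q(t+h')$, where $\mathbf q=\mathbf p-\mathbf p_0$, $\mathbf p\ne\mathbf p_0$, and $h'$ is a new parameter. The distinguished member is $\mathbf q_*(t)=\mathbf p_*-\mathbf p_0$. Property $(*)$ persists, because
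\[
\mathbf q_*(t)-\mathbf q(t+h')=\big(\mathbf q_*(t)-\mathbf q_*(t+h')\big)+(\mathbf q_*-\mathbf q)(t+h').
\]
The first term has degree $n-1\ge1$ and leading coefficient a multiple of $h'e_k$. The second is zero or has leading coefficient a multiple of $e_k$ independent of $h'$.

To see that the process can be made to stop, let $m_j$ be the number of distinct leading coefficients among the $\mathbf q$ of degree $j$. If all the $\mathbf q$ have the same leading term as $\mathbf q_*$, the new family has a smaller $n$, and we choose any base for it. Otherwise, take as the new base a $\mathbf q(t)$ of least degree $j$ among those whose leading term differs from that of $\mathbf q_*$. Then $m_j$ drops by one, and $m_i$ is unchanged for $i>j$. So $(n,m_n,\dots,m_1)$ decreases lexicographically. After a number of steps depending only on $S_1,S_2,k$, we reach $n=1$.

Now the inner integral in \eqref{family} has the form
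\[
\iint f_2(z)\prod_{i=1}^s\tilde f_{i,h}(z+c_i(h)te_k)\,\chi_h(t)\,dt\,dz,
\]
with nonzero polynomials $c_i$. We may assume $s\ge2$ by inserting a constant function. For small $\kappa>0$, all $|c_i(h)|\ge\kappa$ outside a set of $h$ of measure $O(\kappa^c)$. For such $h$, replace $t$ by $t+\sum u_i/c_i$ and $z$ by $z-\sum u_ie_k$, and average over $u\in[0,1]^s$. The $i$-th factor does not depend on $u_i$, and $t$ ranges over an interval of length $O(1/\kappa)$. Expand $\chi_h$ by Fourier inversion and use \eqref{GCS}. This gives $|\Lambda_k|^C\lesssim\kappa^c+\kappa^{-1}\|f_2\|_{U^s}$, and \eqref{PET} follows.

\subsection{Linear phases}
Suppose that $f_2(w,v)=b(w)e(\psi(w)v)$, where $\psi$ takes integer values. We show that
\begin{equation}\label{major}
|\Lambda_k|\lesssim M^{-c}\qquad\text{if $|\psi|\ge M$ wherever $b\ne0$.}
\end{equation}
Write $w=(x,y)$, separating the indices in $S_1$ from those in $S_2$. Call $w$ \emph{popular} if $|\{y':\psi(x,y')=\psi(w)\}|\ge\kappa$. If there are no $y$ variables, every point is popular. We split $b$ accordingly.

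Let $b$ be supported on the unpopular points. By the Cauchy--Schwarz inequality in $(w,t)$, $|\Lambda_k|^2$ is at most the average over $h\in\T$ of forms $\Lambda_k$ with inputs $\partial_hf_0,\partial_hf_1,\partial_hf_2$ and new phases. The function $\partial_hf_2=|b|^2e(h\psi)$ does not depend on $v$. Fixing $v$ and using (b) for $k-1$, we get
\[
|\Lambda_k|^C\lesssim\int_\T\big\||b|^2e(h\psi)\big\|_{(2)}^2\,dh=\sum_{n\in\Z}\big\||b|^2\Id_{\{\psi=n\}}\big\|^2_{(2)} .
\]
A function of $y$ bounded by $1$ and supported on a set of measure $\mu\le\kappa$ has squared norm $O(L^d\mu^2+L^{-2}\mu)$ for every $L\ge1$, which is $O(\kappa^c\mu)$ for a suitable $L$. Hence $|\Lambda_k|\lesssim\kappa^c$.

For each $x$, the function $\psi$ takes at most $1/\kappa$ values on popular points. So the popular part of $f_2$ is a sum of at most $1/\kappa$ functions $b(w)e(\psi(x)v)$ with $|\psi(x)|\ge M$. For each of these,
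\[
f_2(z+\gamma_2^k(t))=b(w+\gamma_2^{k-1}(t))\,e(\psi(x)v)\,e(\psi(x)t^k).
\]
Fix $v$ and use (a) for $k-1$ with $\phi_k=\psi(x)$. Altogether $|\Lambda_k|\lesssim\kappa^c+\kappa^{-1}M^{-c}$, which proves \eqref{major}.

\subsection{Degree lowering}
Let $\mathcal D(z)=\int\Theta_t(z)\chi(t)\,dt$, where
\[
\Theta_t(z+\gamma_2^k(t))=f_0(z)f_1(z+\gamma_1^k(t))\,e\Big(\sum_{j>k}\phi_j(z)t^j\Big).
\]
Thus $\Lambda_k=\int f_2\mathcal D$. We claim that for $s\ge3$ and $0<\delta\le\frac12$,
\begin{equation}\label{lower}
\|\mathcal D\|_{U^s}\ge\delta\quad\Longrightarrow\quad\|\mathcal D\|_{U^{s-1}}\ge\delta^C .
\end{equation}

Let $n=s-2$, and write $\partial_h=\partial_{h_1}\cdots\partial_{h_n}$ for $h\in\T^n$. Hats now denote Fourier coefficients in $v$. By the inverse theorem for the $U^2$ norm, there are an integer valued function $\psi(w,h)$ and a set $\mathcal E$ of pairs $(w,h)$, of measure at least $\delta^C$, on which $|\widehat{\partial_h\mathcal D}(w,\psi(w,h))|\ge\delta^C$. So for some $b(w,h)$ bounded by $1$ and supported in $\mathcal E$,
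\[
\iiint b(w,h)\,e(-\psi(w,h)v)\,\partial_h\mathcal D(w,v)\,dv\,dw\,dh\ge\delta^C .
\]
In $\partial_h\mathcal D$, expand the factor $\mathcal D(w,v+h_1+\dots+h_n)$ as an integral in $t$. Each of the other factors omits some $h_i$. We remove them by the Cauchy--Schwarz inequality in $h_1,\dots,h_n$, keeping $w,v,t$ fixed. With $h^\omega=(h_1^{\omega_1},\dots,h_n^{\omega_n})$ and $\mathcal C$ denoting conjugation, the result is
\[
\int\prod_{\omega\in\{0,1\}^n}\mathcal C^{|\omega|}\Big[b(w,h^\omega)\,e(-\psi(w,h^\omega)v)\,\Theta_t\Big(w,v+\sum_ih_i^{\omega_i}\Big)\Big]\chi(t)\ge\delta^C ,
\]
where the integral is over $t,v,w,h^0,h^1$. For fixed $h^0,h^1$ this is a form $\Lambda_k$ whose last function is a linear phase in $v$ of frequency $-\Psi$, where
\[
\Psi=\sum_\omega(-1)^{|\omega|}\psi(w,h^\omega).
\]
By \eqref{major}, the set of $(w,h^0,h^1)$ with $(w,h^0)\in\mathcal E$ and $|\Psi|\le\delta^{-C}$ has measure at least $\delta^C$. Fix $h^1$ and the value of $\Psi$ by the pigeonhole principle. We obtain a subset of $\mathcal E$ of measure at least $\delta^C$ on which $\psi=\sum_{i=1}^n\psi_i$, where $\psi_i(w,h)$ is integer valued and does not depend on $h_i$. Therefore
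\[
\delta^C\le\iint\Big|\widehat{\partial_h\mathcal D}\Big(w,\sum_i\psi_i\Big)\Big|^2dw\,dh=\int\partial_{h_0}\partial_h\mathcal D(z)\prod_ie(-h_0\psi_i)\,dz\,dh_0\,dh .
\]
By \eqref{GCS}, the right side is at most $\|\mathcal D\|_{U^{n+1}}$. This proves \eqref{lower}.

\subsection{End of the induction}
Suppose $|\Lambda_k|\ge\delta$, with $\delta\le\frac12$. With $\overline{\mathcal D}$ in place of $f_2$, the form equals $\|\mathcal D\|_2^2\ge\delta^2$. By \eqref{PET} and \eqref{lower}, $\|\mathcal D\|_{U^2}\ge\delta^C$. So the form has size at least $\delta^C$ when $f_2$ is replaced by a suitable $b(w)e(\psi(w)v)$. By \eqref{major} and the pigeonhole principle, we may take $\psi$ to be a constant $\psi_0$. For fixed $v$, the resulting form is a form $\Lambda_{k-1}$ with inputs $f_0(\cdot,v)e(\psi_0v)$, $f_1(\cdot,v)$, $b$, and with phases $\psi_0,\phi_{k+1},\dots,\phi_d$. The induction hypothesis now gives (a), and also (b) for $i=1$.

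It remains to prove (b) for $i=2$. By what we have just shown, at the cost of an error $O(M^{-c})$ we may restrict $f_0$ to $\{\max|\phi_j|\le M\}$ and replace $f_1$ by its Fej\'er mean of order $M$ in the variables indexed by $S_1$. Then the product of all the factors other than $f_2$ has $t$-derivative $O(M)$. Integration by parts, Plancherel's theorem and van der Corput's lemma give
\[
|\Lambda_k|\lesssim M^{-c}+M\sup_{0\le t\le1}\Big\|\int_0^tf_2(\cdot+\gamma_2^k(t'))\,dt'\Big\|_2\lesssim M^{-c}+M\|f_2\|_{(2)}^{1/d}.
\]
Optimizing in $M$ completes the induction. \qed

\end{document}
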